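# Pseudorandom Generators for Complex Product Tests in Any Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit pseudorandom generator with seed-length $\tilde O(b+\log(n/\varepsilon))$ that $\varepsilon$-fools every product of functions into the complex unit disk on disjoint, *unknown* blocks of at most $b$ out of $n$ bits. This is optimal up to a factor polylogarithmic in the seed-length. Such a bound was known when the blocks are fixed in advance [GKM18], and for factors with certain fixed finite ranges [Lee19, LV25].

The generator follows the "bounded independence plus noise" approach, with a cheaper substitute for bounded independence. Its analysis rests on two ideas:

1. A nearly logarithmic seed suffices for a hypercontractive tail bound for all *sparse* polynomials.
2. After the variables are hashed, the mean of a low Fourier level of a product is a combination of tensor networks. Sparse polynomials, each involving at most two nodes, certify that these networks have exponentially small value.

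We also obtain nearly optimal generators for generalized halfspaces and combinatorial shapes in any order, for read-once polynomial threshold functions of any degree, and for read-once polynomials modulo any integer.

## 1 Introduction

Many of the tests that we know how to fool with a short seed are products. A parity is a product of signs, and a combinatorial rectangle is a product of indicators. The characteristic function of a sum is a product of complex phases, and it controls the thresholds and residues of that sum. We study such products when the generator does not know which bits feed which factor.

**Definition 1.1.** A *product test* with *block-length* $b$ is a function $F(x)=\prod_i f_i(x_{B_i})$ on $\{\pm1\}^n$, where the blocks $B_i\subseteq[n]$ are disjoint, $|B_i|\le b$, and each $f_i$ takes values in the complex unit disk.

It is a *$(b,w)$-test* if each $f_i$ is computed by a read-once branching program (ROBP) of width $w$ that reads $B_i$ in some order and has the outputs written on its last layer.

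**Definition 1.2.** A random string $X\in\{\pm1\}^n$ *$\varepsilon$-fools* $F$ if $|\mathbf E F(X)-\mathbf EF|\le\varepsilon$, where $\mathbf EF$ is the mean under the uniform distribution. It is an *explicit pseudorandom generator* (PRG) with *seed-length* $s$ if it is computed from $s$ uniform bits in time $\mathrm{poly}(n,s)$.

Gopalan, Kane and Meka [GKM18] achieved seed-length $\tilde O(b+\log(n/\varepsilon))$ for known blocks, where $\tilde O(t)$ stands for $t\cdot\mathrm{polylog}(t)$. Haramaty, Lee and Viola [HLV18] introduced the model with unknown blocks. In this model, Lee and Viola [LV20] obtained seed-length $b\cdot\mathrm{polylog}(n/\varepsilon)$, and the generator of Forbes and Kelley [FK18] gives $O((b+\log(n/\varepsilon))\log^2n)$.

Lee [Lee19] matched the bound for known blocks when the factors are Boolean. For the range $[-1,1]$ his generator loses a logarithmic factor, and he points out that his Fourier bounds fail for the unit disk. For $b=\log n$ and $\varepsilon=1/n$, none of these generators beats $\log^2n$, even for real factors. We close this gap.

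**Theorem 1 (Main Theorem).** *There is an explicit PRG that $\varepsilon$-fools all product tests with block-length $b$, with seed-length $\tilde O(b+\log(n/\varepsilon))$.*

The class contains all parities and all Boolean functions of $b$ bits. Hence seed-length $\Omega(b+\log(n/\varepsilon))$ is necessary for $b\le n$ and $2^{-n/2}\le\varepsilon\le1/4$.

Theorem 1 is the case $w=2^b$ of the next result, which allows much longer blocks when the factors have small width.

**Theorem 2.** *There is an explicit PRG that $\varepsilon$-fools all $(b,w)$-tests, with seed-length*
$$O\big(\log(nw/\varepsilon)\cdot(\log b+\log\log(nw/\varepsilon))^6\big).$$

For $\pm1$-valued factors, Meka, Reingold and Tal [MRT19] obtained seed-length $\log(n/\varepsilon)\cdot O(\log b+\log\log(n/\varepsilon))^{2w+2}$. Besides allowing complex values, Theorem 2 improves the dependence on $w$ from exponential to nearly logarithmic.

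Complex values let us apply the Fourier reductions of [GKM18].

**Theorem 3.** *There are explicit PRGs with error $\varepsilon$ for the following classes, where the $B_i$ are unknown disjoint blocks of size at most $b$.*

1. *Thresholds of sums $\sum_i g_i(x_{B_i})$ of arbitrary real functions, with seed-length $\tilde O(b+\log(n/\varepsilon))$.*
2. *Sums $\sum_i g_i(x_{B_i})$ in a finite abelian group $G$, in statistical distance, with seed-length $\tilde O(b+\log(n|G|/\varepsilon))$.*
3. *Thresholds of real read-once polynomials on $\{0,1\}^n$, with seed-length $\tilde O(\log(n/\varepsilon))$, and read-once polynomials on $\{0,1\}^n$ modulo $m$, with seed-length $\tilde O(\log(nm/\varepsilon))$.*

A read-once polynomial is a linear combination of monomials, of any degrees, on disjoint sets of variables. Item 2 with $G=\mathbb Z_{n+1}$ covers combinatorial shapes. Lee and Viola [LV25] obtained nearly optimal generators when the group or modulus is fixed and each block contributes a Boolean multiple of a group element.

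### 1.1 Bounded independence plus noise

The approach of Ajtai and Wigderson [AW85], as developed in [GMRTV12, HLV18], assigns the variables in rounds. To assign a set $A$, it is enough to fool the *bias function* $\mathrm{Bias}_AF$, the average of $F$ over the variables outside $A$. Forbes and Kelley showed that $k$-wise independence does this for a typical half $A$ of the variables, with $k=O(\log(nw/\varepsilon))$. This costs $k\log n$ bits in each of about $\log n$ rounds. We must remove both logarithmic factors.

**The cost of a round.** For real factors, the Fourier coefficients on level $k$ have small $L_1$-norm, so a small-biased distribution can replace the $k$-wise independent one [Lee19]. For complex factors this argument breaks down. Already the first level of $\exp(\mathrm i\sum_v x_v/\sqrt n)$ has $L_1$-norm $\Theta(\sqrt n)$. The errors on different monomials therefore have to cancel.

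## 2 Proof Overview

The proof has two parts:

1. We fool the first $K$ Fourier levels of any product using about $K$ random bits.
2. We use this distribution in place of bounded independence, and show that a few rounds suffice.

Throughout, $K$ and $\Lambda$ are integers larger than a sufficiently large absolute constant.

### 2.1 Fooling the low Fourier levels

A *normalized product* is defined like a product test, except that we only require $\|f_i\|_2\le1$. We write $F^{=k}$ for the degree-$k$ part of $F$.

**Theorem 4.** *Let $K\ge\log n$. There is an explicit $X\in\{\pm1\}^n$, sampled from an outer and an inner seed of total length $O(K\log^4(Kb))$, with the following property. For every normalized product $F$ with block-length $b$, with probability at least $1-2^{-K}$ over the outer seed,*
$$\big|\mathbf E_{\rm inner}F^{=k}(X)\big|\le2^{-K}\qquad\text{for all }1\le k\le K.$$

To handle level $k$, we hash the variables into $N$ colors, with $\log N$ somewhat larger than $K/k$. We multiply each variable by a sign attached to its color. Making these signs $k$-wise independent costs only $O(k\log N)$ bits. Averaging over them removes every monomial except those in which each color occurs an even number of times.

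The remaining polynomial typically has exponentially small $L_2$-norm. We need it to be small at a pseudorandom point, and the next theorem supplies that point.

**Theorem 5.** *Let $K\ge\log n$. There are $\rho=2^{O(\log^2K)}$ and an explicit $W\in\{\pm1\}^n$ with seed-length $O(K\log K)$ with the following property. Every complex multilinear polynomial $Q$ of degree at most $d\le K$ with at most $2^K$ monomials satisfies*
$$\Pr\big[|Q(W)|>\rho^d\|Q\|_2\big]\le2^{-K}.$$

Our polynomial may have about $n^k$ monomials, so Theorem 5 does not apply directly. We write $F^{=k}$ as a combination of products of sparse polynomials. Pairing up variables of equal color defines a multigraph on these polynomials.

If many edges lie inside disjoint pairs of vertices, we bound each pair separately. Otherwise, we view many vertices as matrices between two sets of their neighbors, and bound their operator norms. Either way we gain a factor $N^{-\Omega(k)}$ while evaluating only polynomials with at most $n^2$ monomials.

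### 2.2 From low levels to product tests

As in [GKM18], we distinguish two cases according to the *total variance* $\sum_i\mathbf{Var}[f_i]$.

**Theorem 6.** *Let $\Lambda\ge\log(nw)$ and $V\ge1$. There is an explicit PRG with seed-length $O(\Lambda\log^6(\Lambda bV))$ that $2^{-\Lambda}$-fools all $(b,w)$-tests of total variance at most $V$.*

After $O(\log(\Lambda bV))$ rounds, such a test has almost no weight on high levels, and Theorem 4 fools what remains. One difficulty is that the surviving variables are correlated with the assigned values. We overcome it by showing that the rounds also fool certain tests that depend on the set of survivors.

A test of high variance has mean close to zero. Here we apply an aggressive restriction at each of a few scales and XOR the resulting generators, a strategy from [MRT19]. As in [LV25], we exploit the blocks that retain a single variable. The blocks that retain several variables have low total variance, so Theorem 6 controls them.

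### 2.3 Organization

Section 3 collects standard tools. Sections 4, 5 and 6 prove Theorems 5, 4 and 6, respectively. Section 7 proves Theorem 2, and Section 8 derives Theorem 3.

## 3 Preliminaries

Logarithms are in base 2. We write $x^S=\prod_{v\in S}x_v$, and $x\odot y$ for the coordinatewise product. For a complex function, $\mathbf{Var}[f]=\mathbf E|f-\mathbf Ef|^2$.

By adding constant factors, we assume that the blocks partition $[n]$. The class of $(b,w)$-tests is closed under fixing variables: we keep the blocks, and the programs ignore the fixed variables. It is also closed under *shifts* $x\mapsto x\odot y$, which preserve the mean and variance of each factor. The Fourier expansion of $\mathrm{Bias}_AF$ consists of the terms of $F$ with $S\subseteq A$.

### 3.1 Standard generators

An $r$-wise independent function $[n]\to\{0,1\}^a$ can be sampled with $O(r(a+\log n))$ bits. A $\delta$-biased one can be sampled with $O(\log(na/\delta))$ bits [NN93]. Under the latter, every system of affine equations over $\mathbb F_2$ in the output bits holds with probability within $\delta$ of its uniform probability.

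By [GKM18, Theorem 1.1], product tests with block-length 1 are $1/8$-fooled by an explicit PRG with seed-length $O(\log n(\log\log n)^2)$. Choose seeds for this PRG along a walk on a constant-degree expander. The expander Chernoff bound [Hea08], applied to real and imaginary parts, gives the following.

**Lemma 3.1.** *Let $\Lambda\ge\log n$. With $O(\Lambda\log^2\Lambda)$ bits one can explicitly sample a list $y^1,\dots,y^L\in\{\pm1\}^n$, where $L=O(\Lambda)$ is a power of two, with the following property. For every product test $g$ with block-length 1, the average of $g$ on the list is within $3/8$ of $\mathbf Eg$, except with probability $2^{-4\Lambda}$.*

### 3.2 Standard inequalities

- **Hypercontractivity** [OD14, Ch. 9]. A real polynomial $P$ of degree $d$ satisfies $\|P\|_q\le(q-1)^{d/2}\|P\|_2$ for $q\ge2$. Also, $\|\sum_S3^{-|S|/2}\hat g(S)x^S\|_4\le\|g\|_2$. The second inequality holds for complex $g$ as well, since the noise operator is an averaging operator.
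- **Moments** [BR94]. If $Z$ is a sum of independent $[0,1]$-valued variables, $\mu=\mathbf EZ$, and $q\ge4$ is even, then $\mathbf E(Z-\mu)^q\le8(q\mu+q^2)^{q/2}$.
- **Chebyshev.** For such a $Z$, if $\mu\ge2j$ and $j\ge4$, then $\Pr[Z\ge j]\ge1/2$.
- **Sunflowers** [ER60]. Among more than $i!\,t^i$ sets of size $i$, there are $t+1$ whose pairwise intersections all equal one set, the *kernel*. Their parts outside the kernel are the *petals*.

### 3.3 A counting lemma

**Lemma 3.2.** *Let $u_i\ge0$ with $\sum_i u_i\le V$, where $V\ge1$. For $R\subseteq[n]$, put $u(R)=\prod_{i:R\cap B_i\ne\emptyset}u_i$. Then $\sum_{|R|=j}u(R)\le e(2bV)^j$. If we sum only over sets that meet no block in exactly one element, the bound is $e(b\sqrt V)^j$.*

*Proof.* The first sum is at most $\zeta^{-j}\prod_i(1+u_i(e^{b\zeta}-1))$ for every $\zeta>0$. Take $\zeta=1/(2bV)$. For the second, replace $e^{b\zeta}-1$ by $e^{b\zeta}-1-b\zeta\le(b\zeta)^2$, with $\zeta=1/(b\sqrt V)$. ∎

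## 4 A tail bound for sparse polynomials

In this section we prove Theorem 5. We repeatedly hash $N^2$ variables down to $N$, using the gradually increasing independence of [KMN11, CRSW13, GKM18]. The main point is that each step increases the norm by at most $K^{O(d)}$.

Given a hash function $h$, we call $h(v)$ the *color* of $v$. A set is *even* if every color occurs in it an even number of times. A matching is *monochromatic* if the two ends of each edge have the same color.

**Lemma 4.1.** *Let $N$ be a power of two with $K^{100}\le N\le2^K$, and let $r=\lceil64K/\log N\rceil\le K$. Let $h:[N^2]\to[N]$ and $D\in\{\pm1\}^{N^2}$ be independent, each $6r$-wise independent. Let $Q$ be a polynomial in $N^2$ variables, of degree at most $d\le K$ and with at most $2^K$ monomials. Define $Q'(z)=Q(D\odot(z\circ h))$ for $z\in\{\pm1\}^N$. Then $\|Q'\|_2\le K^{O(d)}\|Q\|_2$, except with probability $2^{-2K}$.*

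*Proof.* The real polynomial $R=|Q|^2$ has degree at most $2d$ and at most $4^K$ monomials. By hypercontractivity, $\|R\|_2\le3^d\|Q\|_2^2$. Scale so that $\|R\|_2=1$. It suffices to prove the bound $K^{O(d)}$ for
$$\|Q'\|_2^2=\sum_{S\text{ even}}\hat R(S)D^S.\tag{1}$$

**Large sets.** Suppose that $S$ is even and $2r\le|S|\le2K$. Match its least unmatched element to another element of the same color, and repeat $r$ times. There are at most $(2K)^r$ possible outcomes, each monochromatic with probability $N^{-r}$. So no set of size at least $2r$ contributes to (1), except with probability $4^KN^{-r/2}$.

**Cores.** Fix $j<r$ with $j\le d$. Consider all perfect matchings $M$ of sets $V(M)$ of size $2j$ with $a_M:=\hat R(V(M))\ne0$. In total, these matchings have at most $4^K(4r)^r$ submatchings. For a matching $C$, let
$$\mathrm{wt}(C)=\sum_{M\supseteq C}a_M^2\le(2j)^j.$$

Put $\kappa=\sqrt N$. As in the usual extraction of a spread family (see [ALWZ21]), choose for each $M$ a subset $C\subseteq M$ maximizing $\mathrm{wt}(C)\kappa^{|C|}$. Call it the *core* of $M$. The cores do not depend on $h$ or $D$, and they have two properties:

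- **(a)** If $M$ has core $C$ and $A\subseteq M\setminus C$, then $\mathrm{wt}(C\cup A)\le\kappa^{-|A|}\mathrm{wt}(C)$.
- **(b)** At most $(r\kappa)^a$ cores extend a given matching $C'$ by $a$ edges.

Property (a) is immediate. For (b), each such core has weight at least $\kappa^{-a}\mathrm{wt}(C')$, while their weights sum to at most $j^a\mathrm{wt}(C')$.

Let $\theta_M$ indicate that $M$ is the lexicographically first monochromatic perfect matching of $V(M)$. The sets of size $2j$ contribute $\sum_CD^{V(C)}Z_C$ to (1), where
$$Z_C=\sum_{M\text{ with core }C}a_M\theta_MD^{V(M\setminus C)}.$$
Note that $Z_C=0$ unless $C$ is monochromatic.

**Claim 4.2.** *For each core $C$, we have $\Pr[|Z_C|>\sqrt{\mathrm{wt}(C)}]\le N^{-r/8}$.*

*Proof.* Let $p=j-|C|$. The case $p=0$ is trivial. Otherwise choose an even $q$ with $r\le pq\le3r$. For fixed $h$, the nonzero terms of $Z_C$ are distinct monomials of degree $2p$ in $D$. Hence
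$$\mathbf E_DZ_C^q\le q^{pq}\Big(\sum_{M\text{ with core }C}a_M^2\,\mathbf 1[M\setminus C\text{ is monochromatic}]\Big)^{q/2}.$$

Expand the power, and average over $h$ one matching at a time. The earlier matchings $M\setminus C$ cover at most $3r$ vertices, on whose colors we condition. If the next matching has exactly $a$ edges inside this vertex set, it is monochromatic with probability at most $N^{-(p-a)}$. There are at most $(9r^2)^a$ choices for these edges. By (a), each step therefore contributes a factor of at most
$$\mathrm{wt}(C)\sum_{a=0}^p(9r^2/\kappa)^aN^{-(p-a)}\le\mathrm{wt}(C)(10r^2/\kappa)^p.$$
Thus
$$\mathbf EZ_C^q\le\mathrm{wt}(C)^{q/2}(10r^2q^2/\kappa)^{pq/2}\le\mathrm{wt}(C)^{q/2}N^{-r/8},$$
and Markov's inequality applies. ∎

**Claim 4.3.** *Except with probability $4^K(4r)^r\,rN^{-r/4}$, for every $i\le j$ there are at most $i!(2r^2)^i$ monochromatic cores of size $i$.*

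*Proof.* Otherwise, some $2r^2+1$ monochromatic cores form a sunflower of edge sets. Let its petals have size $a\ge1$, and put $u=\lceil r/a\rceil$.

Greedily choose $u$ petals so that none has an edge inside the vertex set of the earlier ones. This is possible because that vertex set has size less than $2r$. It spans at most $2r^2$ edges, each belonging to at most one petal.

A fixed sequence of this kind is monochromatic with probability $N^{-ua}$. By (b), there are at most $(r\kappa)^{ua}$ sequences for a given kernel and a given $a$. Since $(r\kappa/N)^{ua}\le N^{-r/4}$, a union bound over kernels and $a$ proves the claim. ∎

When the conclusions of both claims hold for all $j$ and $C$, the sum (1) is at most
$$\sum_{j\le d}(j+1)\,j!\,(2r^2)^j(2j)^{j/2}=K^{O(d)}.$$
The total failure probability is at most
$$4^K\big(N^{-r/2}+r(4r)^r(N^{-r/8}+rN^{-r/4})\big)\le4^KN^{-r/16}\le2^{-2K}.\qquad∎$$

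*Proof of Theorem 5.* Pad the number of variables to the least number of the form $2^{2^t}$ that is at least $n$. Apply Lemma 4.1 with fresh randomness until fewer than $K^{200}$ variables remain, and set those to 1. Composing the substitutions defines $W$.

There are $O(\log K)$ steps, each using $O(r\log N)=O(K)$ bits. No step increases the degree or the number of monomials. Except with probability $2^{-K}$, the final polynomial has norm at most $K^{O(d\log K)}\|Q\|_2$. It has at most $K^{200d}$ monomials, so by Cauchy–Schwarz its value is at most $K^{100d}$ times its norm. ∎

## 5 Fooling the low Fourier levels of a product

In this section we prove Theorem 4. We reduce to products of sums of disjoint monomials, and then analyze one such product.

**The construction.** Let $\ell=\log(Kb)$, $K_1=\lceil C_1K\ell^2\rceil$ and $K_2=\lceil C_2K\ell^3\rceil$, for large constants $C_1\ll C_2$. Sample the following independently:

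1. The string $W$ of Theorem 5, with parameter $K_2$.
2. For $0\le r\le\lceil\log K\rceil$, a $2^{-2K_1}$-biased function $h_r:[n]\to\{0,1\}^{\nu_r}$, where $\nu_r=\lceil K_1/2^r\rceil$.
3. For each such $r$, a $2^r$-wise independent function $z_r:\{0,1\}^{\nu_r}\to\{\pm1\}$.

Output
$$X_v=W_v\prod_rz_r(h_r(v)).$$
The $z_r$ form the inner seed, of length $O(K_1\log K)$. The rest is the outer seed. The total length is $O(K\ell^4)$. For large $K$ we have $\log K_2\le2\ell$. Hence $\log\rho=O(\ell^2)$, with a constant independent of $C_1$ and $C_2$.

### 5.1 From products to sums of disjoint monomials

A *simple sum* of degree $d\ge1$ is a polynomial $\sum_Ta_Tx^T$, where the sets $T$ are pairwise disjoint, $|T|=d$, and $\sum_T|a_T|^2\le1$.

**Lemma 5.1.** *For every normalized product $F$ there is a family $\mathcal P$ of at most $4n(b+1)^K$ simple sums with the following property. For $1\le k\le K$, the polynomial $F^{=k}$ is a linear combination of products of members of $\mathcal P$. Each product has degree $k$ and its factors use disjoint variables. The absolute values of the coefficients sum to at most $(36bK)^k$.*

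*Proof.* Pad the number of factors to a power of two, at most $2n$, using the constant 1. Place the factors at the leaves of a complete binary tree, whose height is at most $2K$.

For a node $I$, let $F_I$ be the product of the factors below it. Write $F_I=\mu_I+L_I+R_I$, where the three parts contain the monomials meeting zero, one, and at least two blocks. At a leaf, $R_I=0$. If $I$ has children $I',I''$, then
$$R_I=\mu_{I''}R_{I'}+\mu_{I'}R_{I''}+(L_{I'}+R_{I'})(L_{I''}+R_{I''}).$$
This expands $R_I$ into terms $\gamma L_{I_1}\cdots L_{I_s}$ on disjoint subtrees. Put $\tau=1/(18K)$, and give such a term the *cost* $|\gamma|\tau^s\prod_c\|L_{I_c}\|_2$.

Let $\phi_I=1-|\mu_I|$. Then $\|L_I\|_2^2\le1-|\mu_I|^2\le2\phi_I$. Moreover, each of $\phi_{I'}$, $\phi_{I''}$ and $|\mu_{I''}|\phi_{I'}+|\mu_{I'}|\phi_{I''}$ is at most $\phi_I$.

We claim that at height $H$ the total cost of $R_I$ is at most $9\tau^2H\phi_I$. By induction, the first two summands above cost at most $9\tau^2(H-1)\phi_I$. Since $9\tau H\le1$, each parenthesis costs at most $3\tau\sqrt{\phi_I}$. This proves the claim. At the root, it follows that $F-\mathbf EF$ has cost at most 1.

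Number the positions within each block. For nonempty $J\subseteq[b]$, let $L_{I,J}$ contain the monomials of $L_I$ that occupy exactly the positions $J$ in their block. Let $\mathcal P$ consist of the simple sums $L_{I,J}/\|L_I\|_2$ with $L_I\ne0$ and $|J|\le K$.

Only terms with $s\le k$ contribute to $F^{=k}$. Each has at most $(2b)^k$ choices of $J_1,\dots,J_s$ with total size $k$. The absolute values of the coefficients therefore sum to at most $(2b/\tau)^k$. ∎

### 5.2 Hashing a product of simple sums

Fix $k\le K$, and let $r=\lceil\log k\rceil$, $h=h_r$, $z=z_r$ and $N=2^{\nu_r}$. Then
$$2^{K_1/2}\le N^k\le2^{2K_1}.\tag{2}$$
In particular, $h$ is $N^{-k}$-biased. We write $h(T)$ for the tuple of colors of the elements of $T$, listed in the order of the elements.

A monomial of a simple sum of degree $d$ is *light* if $|a_T|^2\le N^{-d/4}$, and *heavy* otherwise. The absolute values of the heavy coefficients sum to at most $N^{d/8}$.

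We now specify the sparse polynomials that we need to be small. Take two polynomials $\sum a_Tx^T$ and $\sum a'_{T'}x^{T'}$, of degrees $d,d'\le k$. Each may be the light part of a member of $\mathcal P$, its conjugate, or the constant 1. A *certificate* is a function
$$Q(y)=\sum_{T,T'}a_Ta'_{T'}\,\chi(h(T),h(T'))\,\mathbf 1[(h(T),h(T'))\in\mathcal E]\,y^Ty^{T'}.$$
Here $\chi$ is a character of $(\mathbb F_2^{\nu_r})^{d+d'}$. The set $\mathcal E$ is specified by choosing at most one condition for each of the $d+d'$ positions. The condition prescribes its color, or requires it to agree with another specified position.

We call $y$ *tame* for $h$ if every certificate satisfies $|Q(y)|\le\rho^{d+d'}\|Q\|_2$.

**Lemma 5.2.** *Let $P_1,\dots,P_s\in\mathcal P$ use disjoint variables and have degrees $d_1+\dots+d_s=k$. There is a function $\Gamma(h)\ge0$ with $\mathbf E\,\Gamma\le(8k^3\rho)^kN^{-k/4000}$ such that every $y$ that is tame for $h$ satisfies*
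$$\Big|\mathbf E_z\prod_cP_c(y\odot(z\circ h))\Big|\le\Gamma(h).$$

*Proof.* **Expanding the heavy monomials.** Write each $P_c$ as its light part plus its heavy monomials, and expand the product. Each term is a scalar times $x^{T_0}\prod_{c\in\mathcal L}P_c^{\rm light}$, for one of at most $2^k$ sets $\mathcal L$. For a given $\mathcal L$, the size $k_0=|T_0|$ is fixed, and the absolute values of the scalars sum to at most $N^{k_0/8}$.

Fix one term. It has $k$ *legs*: the elements of $T_0$, called *fixed* legs, and $d_c$ positions for each $c\in\mathcal L$. A choice $\mathbf T=(T_c)_{c\in\mathcal L}$ of light monomials places $k$ distinct variables on the legs. Averaging over $z$ keeps exactly the choices for which these variables form an even set.

**The multigraph.** Apply Möbius inversion on the lattice of partitions of the legs. It expresses the indicator of evenness as a linear combination of indicators that the colors are constant on each class of a partition $\pi$. Only partitions with classes of even size occur, since this property is preserved by coarsening. There are at most $k^k$ partitions and each Möbius coefficient has absolute value at most $k!$. So the absolute values of the coefficients sum to at most $k^{3k}$.

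Fix $\pi$, and a perfect matching $M$ of the legs that refines it. For any $M'\subseteq M$, multiplying the indicator for $\pi$ by $\mathbf 1[M'\text{ is monochromatic}]$ leaves it unchanged. The indicator for $\pi$ is that of a linear subspace, so it is an average of characters. It therefore suffices to bound
$$\mathrm{val}=\sum_{\mathbf T}\chi(\text{colors of the legs})\,\mathbf 1[M'\text{ is monochromatic}]\prod_{c\in\mathcal L}a_{T_c}y^{T_c},$$
for an $M'$ of our choice, uniformly over characters $\chi$ and tame $y$. Note that $\chi$ factors over the legs. We will give a bound $|\mathrm{val}|\le\gamma(h)$ with
$$N^{k_0/8}\,\mathbf E\gamma\le(4\rho)^kN^{-k/4000}.\tag{3}$$
Summing these bounds over the terms and partitions, with the absolute values of their coefficients, defines $\Gamma$ and proves the lemma.

The edges of $M$ that avoid the fixed legs form a multigraph on $\mathcal L$. Each vertex with a neighbor other than itself chooses a *favorite*: such a neighbor with which it shares the most edges. Call an edge of $M$ *internal* if it touches a fixed leg, is a loop, or joins two mutual favorites. Let $E_0$ be the number of internal edges. Then $k_0\le2E_0$.

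**Case 1: $E_0\ge k/1000$.** Let $M'$ consist of the internal edges. Partition $\mathcal L$ into pairs of mutual favorites and singletons. Up to sign, $\mathrm{val}$ is a product of one certificate per part, times the indicator that the edges between fixed legs are monochromatic. Within each certificate, distinct choices give distinct monomials. Tameness gives $|\mathrm{val}|\le\gamma:=\rho^k\sqrt{\beta(h)}$, where
$$\beta(h)=\sum_{\mathbf T}\mathbf 1[M'\text{ is monochromatic}]\prod_c|a_{T_c}|^2.$$
The variables on the legs are distinct, so $\mathbf E\beta\le N^{-E_0}+N^{-k}\le2N^{-E_0}$. The left side of (3) is therefore at most $\sqrt2\rho^kN^{-E_0/4}$, as required.

**Case 2: $E_0<k/1000$.** We divide $\mathcal L$ into left, middle and right vertices. For a middle vertex $c$, let $\lambda_c$ and $\lambda'_c$ count its edges to left and right vertices. We claim that some division satisfies
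$$\Delta:=\sum_{c\text{ middle}}\min(\lambda_c,\lambda'_c)\ge\frac{k/2-E_0}{54}.\tag{4}$$

To see this, let $e_c$ count the edges from $c$ to other vertices that are not its favorite. Every non-internal edge is counted at some endpoint, so $\sum_ce_c\ge k/2-E_0$.

Greedily split the neighbors of $c$ into two sets, receiving $A\ge A'$ edges from $c$, with $A-A'$ at most the number of edges to the favorite. Then $A'\ge e_c/2$. Now divide the vertices uniformly at random. Let $\xi$ count the edges from $c$ to left vertices in the first set, and let $\xi'$ count those to right vertices in the second.

These variables are independent, and $\min(\xi,\xi')\ge\xi\xi'/A$ when $A>0$. So the minimum has expectation at least $A'/9$. Independently, $c$ is a middle vertex with probability $1/3$. Summing over $c$ proves (4).

Let $M'$ consist of the left–middle and middle–right edges. For each $c\in\mathcal L$, define an array $G_c$ indexed by the colorings of its legs in $M'$. An entry is the sum of $a_Ty^T$ over the light monomials of $P_c$ consistent with that coloring, each multiplied by its sign from $\chi$.

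For a middle vertex, regard $G_c$ as a matrix, with rows indexed by its left colors and columns by its right colors. Then, with the indices matched according to $M'$,
$$\mathrm{val}=\pm\Big(\bigotimes_{\rm left}G_c\Big)^{\!\top}\Big(\bigotimes_{\rm middle}G_c\Big)\Big(\bigotimes_{\rm right}G_c\Big).$$
The entries of $G_c$ are certificates whose squared $L_2$-norms sum to at most 1. Thus every left or right vector has Euclidean norm at most $\rho^{d_c}$.

For a middle vertex, each entry of $G_cG_c^*$ is a certificate. Its terms with $T=T'$ are constants, and they occur only on the diagonal. Any other monomial $y^{T\cup T'}$ arises from at most two ordered pairs. Consequently, the squared $L_2$-norms of the entries sum to at most
$$\beta_c(h)=\sum_T|a_T|^4+\sum_{T\ne T'}|a_T|^2|a_{T'}|^2\big(\mathbf 1[\text{left colors agree}]+2\cdot\mathbf 1[\text{right colors agree}]\big).$$
Here $T,T'$ range over the light monomials of $P_c$. Tameness gives
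$$\|G_c\|_{\rm op}^4\le\|G_cG_c^*\|_F^2\le\rho^{4d_c}\beta_c.$$
We may therefore take $\gamma=\rho^k\big(\prod_{\rm middle}\beta_c\big)^{1/4}$.

For a uniform $h$, the $\beta_c$ are independent, and lightness gives
$$\mathbf E\beta_c\le N^{-d_c/4}+N^{-\lambda_c}+2N^{-\lambda'_c}\le4N^{-\min(\lambda_c,\lambda'_c)/4}.$$
Their product is a nonnegative combination of indicators of linear systems, with total weight at most $3^s$. For our small-biased $h$, its expectation is thus at most $2\cdot4^sN^{-\Delta/4}$. Jensen's inequality gives $\mathbf E\gamma\le(4\rho)^kN^{-\Delta/16}$. Finally,
$$\frac{k_0}8-\frac\Delta{16}\le\frac{E_0}4-\frac{k/2-E_0}{864}\le-\frac k{4000},$$
which proves (3). ∎

### 5.3 Proof of Theorem 4

Fix all the hash functions. For each $k$, the number of certificates is at most
$$(2|\mathcal P|+1)^2\big(N(N+2k+1)\big)^{2k}=2^{O(K_1)}.$$
Each has degree at most $2K$ and at most $n^2$ monomials. There are $2^{O(K_1\log K)}$ inner seeds.

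Apply Theorem 5 to all the corresponding shifts of all certificates. For large $C_2$, except with probability $2^{-2K}$ over $W$, the string
$$y_v=W_v\prod_{r\ne\lceil\log k\rceil}z_r(h_r(v))$$
is tame for every $k$ and every inner seed.

In that event, Lemmas 5.1 and 5.2 bound $|\mathbf E_{\rm inner}F^{=k}(X)|$ by a nonnegative function of $h_{\lceil\log k\rceil}$. By (2), its expectation is at most
$$(288bK^4\rho)^K\,2^{-K_1/8000}\le2^{-3K}$$
for large $C_1$. It therefore exceeds $2^{-K}$ with probability at most $2^{-2K}$. The total failure probability is at most $(K+1)2^{-2K}\le2^{-K}$. ∎

## 6 A pseudorandom generator for tests of low variance

In this section we prove Theorem 6. We first combine Theorem 4 with the decomposition of Forbes and Kelley. We then assign most of the variables and show that the test simplifies.

Throughout, $K\ge100\log(nw)$, $k=\lfloor K/10\rfloor$, and $X$ is the string from Theorem 4.

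### 6.1 Controlling the high levels

Let $F$ be a $(b,w)$-test. Order its variables block by block, following the order of the program within each block. For $v\in B_i$ and a vertex $\sigma$ in the layer that reads $v$, put
$$F_{v,\sigma}=f_1\cdots f_{i-1}\cdot\mathbf 1[\text{program }i\text{ reaches }\sigma].$$
There are at most $nw$ such functions.

**Lemma 6.1.** *For every $A\subseteq[n]$,*
$$|\mathbf E\,\mathrm{Bias}_AF(X)-\mathbf EF|\le2^{-K/3}+\sum_{v,\sigma}\big\|(\mathrm{Bias}_AF_{v,\sigma})^{=k}\big\|_2.$$

*Proof.* As in [FK18], group the monomials of degree greater than $k$ by their $(k+1)$-st variable:
$$F=\sum_{j\le k}F^{=j}+\sum_{v,\sigma}F_{v,\sigma}^{=k}\cdot x_v\cdot G_{v,\sigma}.$$
Here $G_{v,\sigma}$ is half the difference between the two continuations from $\sigma$, including all later factors. It depends only on variables after $v$, and $|G_{v,\sigma}|\le1$.

Averaging over the variables outside $A$ shows that $\mathrm{Bias}_AF$ differs from its part of degree at most $k$ by at most $\sum_H|H^{=k}|$, pointwise. In this sum, $H$ ranges over the functions $\mathrm{Bias}_AF_{v,\sigma}$.

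If $k>n$, these terms vanish. Otherwise let $\omega,\omega'$ be independent uniform $(n+1)$-st roots of unity. Using the multilinear extension of $H$,
$$|H^{=k}(x)|^2=3^k\,\mathbf E_{\omega,\omega'}\Big[(\omega'/\omega)^k\,H(\omega x/\sqrt3)\,\overline{H(\omega'x/\sqrt3)}\Big].$$
By hypercontractivity, each block factor of $H(\omega x/\sqrt3)$ has $L_4$-norm at most 1. So for fixed $\omega,\omega'$, the bracket is a normalized product. The left side has degree at most $2k$, so we may truncate the bracket to that degree.

Apply Theorem 4 to all these products and to $\mathrm{Bias}_AF$. Except with probability $5(nw)^32^{-K}$ over the outer seed, levels $1,\dots,k$ of $\mathrm{Bias}_AF$ contribute at most $k2^{-K}$, and every $H$ satisfies
$$\mathbf E_{\rm inner}|H^{=k}(X)|^2\le\|H^{=k}\|_2^2+2k\,3^k2^{-K}.$$
Any other outer seed contributes error at most 2. The lemma follows from Cauchy–Schwarz, since
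$$10(nw)^32^{-K}+k2^{-K}+nw\sqrt{2k\,3^k2^{-K}}\le2^{-K/3}.\qquad∎$$

### 6.2 Assigning most of the variables

Sample independent sets $S_1,\dots,S_t\subseteq[n]$ with $2^{-K}$-biased indicator vectors, and independent copies $X^1,\dots,X^{t+1}$ of $X$. In round $r\le t$, use $X^r$ to assign the variables in
$$A_r=(S_1\cap\dots\cap S_{r-1})\setminus S_r.$$
The set of survivors is $T=S_1\cap\dots\cap S_t$. **The generator** fills $T$ using $X^{t+1}$. For the analysis, let $\tilde X$ be the string obtained by filling $T$ uniformly instead.

Consider a family of $(b,w)$-tests $\Phi^T=\prod_i\varphi_i^T$, indexed by $T\subseteq[n]$, in which only the output labels of the programs depend on $T$. Call it *admissible* if for every $i$, and after every fixing of some of the variables,
$$\sum_S\max_T|\widehat{\varphi_i^T}(S)|^2\le1.$$
By Parseval, a test that does not depend on $T$ is admissible.

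**Lemma 6.2.** *Let $U$ be uniform and independent of $T$. Every admissible family satisfies*
$$|\mathbf E\Phi^T(\tilde X)-\mathbf E\Phi^T(U)|\le\eta:=t\,2^{-K/30}.$$

*Proof.* Replace uniform bits by $X^r$ on $A_r$, for $r=1,\dots,t$ in turn. In step $r$, condition on the earlier rounds, and let $\Psi^T$ be the resulting restriction of $\Phi^T$. For each value of $S_r,\dots,S_t$, Lemma 6.1 with $A=A_r$ bounds the error of this step.

Let $a(S)=\max_T|\widehat{\Psi^T_{v,\sigma}}(S)|$. Fourier coefficients multiply across blocks, and the indicator of reaching $\sigma$ does not depend on $T$. So admissibility gives $\sum_Sa(S)^2\le1$. Hence
$$\mathbf E\big\|(\mathrm{Bias}_{A_r}\Psi^T_{v,\sigma})^{=k}\big\|_2^2\le\sum_{|S|=k}a(S)^2\Pr[S\cap S_r=\emptyset]\le2^{1-k}.$$
The step has error at most $2^{-K/3}+nw\,2^{(1-k)/2}\le2^{-K/30}$. ∎

### 6.3 Proof of Theorem 6

Let $\ell=\log(\Lambda bV)$. Set $j=8\Lambda$, $t=\lceil C_3\ell\rceil$ and $K=\lceil C_4\Lambda\ell\rceil$, for large constants $C_3\ll C_4$. The seed-length is $O(tK\ell^4)=O(\Lambda\ell^6)$. Every set $R$ of size $j$ satisfies
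$$\Pr[R\subseteq T]\le(2^{-j}+2^{-K})^t\le2^{-jt/2}.\tag{5}$$

Let $F=\prod_if_i$ have total variance at most $V$. Define
$$\psi_i=|f_i-\mathbf Ef_i|^2/4\in[0,1],\qquad\theta=1/(9V),\qquad d_i=|B_i\cap T|.$$
In this proof, a bar denotes the average over the survivors, given the first $t$ rounds. We establish three properties of the restriction.

**(i) Except with probability $2^{-j}$, every $d_i$ is at most $j$.** By (5), the failure probability is at most $nb^j2^{-jt/2}\le2^{-j}$.

**(ii) Except with probability $2^{2-j}$, we have $\sum_i2\theta\bar\psi_i\le2j$.** Given $x$, let $Z$ be a sum of independent Bernoulli variables with means $2\theta\psi_i(x)$. For uniform $x$ these variables are independent and $\mathbf EZ\le1/18$. So $\Pr[Z\ge j]\le2^{-j}$.

By Fourier inversion modulo $n+1$, the function $\Pr[Z\ge j\mid x]$ is a linear combination of the $(b,w)$-tests $\prod_i(1-2\theta\psi_i+2\theta\psi_i\omega)$ with $|\omega|=1$. The absolute values of its coefficients sum to at most $n+1$. Thus for $x=\tilde X$,
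$$\Pr[Z\ge j]\le2^{-j}+(n+1)\eta\le2^{1-j}.$$
Given the restriction, the summands of $Z$ are independent with means $2\theta\bar\psi_i$. If (ii) fails, Chebyshev gives $Z\ge j$ with conditional probability at least $1/2$. This proves (ii).

For the third property, let $\zeta$ be complex with $|\zeta|=\theta/(2b)$, and define
$$\varphi_i^T=1-2\theta\psi_i+\big((1+\zeta)^{d_i}-1\big)\psi_i.$$
Since $|(1+\zeta)^{d_i}-1|\le\theta$, we have $|\varphi_i^T|\le1-\theta\psi_i$. The family is admissible, because after any fixing of variables,
$$\sum_S\max_T|\widehat{\varphi_i^T}(S)|^2\le(1-\theta\,\mathbf E\psi_i)^2+9\theta^2\,\mathbf E\psi_i^2\le1.$$
The coefficient of $\zeta^j$ in $\prod_i\varphi_i^T$ is the nonnegative function
$$\Xi=\sum_{R\subseteq T,\ |R|=j}\ \prod_{i:R\cap B_i\ne\emptyset}\psi_i\prod_{i:R\cap B_i=\emptyset}(1-2\theta\psi_i).$$

**(iii) Except with probability $2^{-j}$, we have $\bar\Xi\le(8e^4)^{-j}$.** Extract this coefficient by Cauchy's formula and apply Lemma 6.2. Bound its mean under $U$ using Lemma 3.2 and (5). For large $C_3$ and $C_4$, this gives
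$$\mathbf E\,\Xi(\tilde X)\le e(2bV)^j2^{-jt/2}+(18bV)^j\eta\le(16e^4)^{-j}.$$
Markov's inequality proves (iii).

Suppose that all three properties hold, and let $F'=\prod_if_i'$ be the restricted test. We have $\mathbf{Var}[f'_i]\le4\bar\psi_i$. By (ii), $\prod_i(1-2\theta\bar\psi_i)\ge e^{-4j}$.

By (i), the last factor of $F'_{v,\sigma}$ has degree at most $j$. Since $k\ge2j$, a monomial of degree $k$ must contain $j$ survivors from the earlier blocks. A union bound over these sets of survivors gives
$$\|(F'_{v,\sigma})^{=k}\|_2^2\le\sum_{R\subseteq T,\ |R|=j}\ \prod_{i:R\cap B_i\ne\emptyset}\mathbf{Var}[f_i']\le(4e^4)^j\,\bar\Xi\le2^{-j}.$$

By Lemma 6.1 with $A=[n]$, the string $X^{t+1}$ fools $F'$ with error $2^{-K/3}+nw2^{-j/2}$. Together with Lemma 6.2 for $F$, the total error is at most
$$\eta+12\cdot2^{-j}+2^{-K/3}+nw2^{-j/2}\le2^{-\Lambda}.\qquad∎$$

## 7 A pseudorandom generator for all product tests

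In this section we prove Theorem 2, and hence Theorem 1. We multiply the generator of Theorem 6 by a few sparse strings, one for each range of the total variance.

### 7.1 The generator

Let $\Lambda$ be $\lceil\log(nw^2/\varepsilon)\rceil$ plus a large integer constant. Let $M\in[10\Lambda,20\Lambda]$ be a power of two. Define
$$u_0=\lceil10\log(b\Lambda)\rceil,\qquad u_{s+1}=\lfloor1.1u_s\rfloor,\qquad V_0=2^{10u_0}.$$
The *scales* are the $O(\log\Lambda)$ numbers $u_s$ with $10u_s\le\log n$.

Let $X^{\rm low}$ be the generator of Theorem 6 for width $w^2$, total variance $V_0$ and error $2^{-40\Lambda}$. Independently for each scale $u$, sample a string $Y^u$ as follows:

1. Sample a $2^{-200\Lambda}$-biased function $h:[n]\to\{0,1\}^{8u}$, identifying its range with $[2^{8u}]$. Call $v$ *alive*, with color $h(v)$, if $h(v)\le M$.
2. Sample the list $y^1,\dots,y^L$ of Lemma 3.1.
3. Sample a uniform $\alpha\in[L]^M$. If $v$ is alive with color $a$, set $Y^u_v=y_v^{\alpha_a}$. Otherwise set $Y_v^u=1$.

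The output is the coordinatewise product of $X^{\rm low}$ and all the $Y^u$. The seed-length is $O(\Lambda\log^6(b\Lambda))+O(\Lambda\log^3\Lambda)$, as claimed.

### 7.2 Proof of Theorem 2

Let $F$ be a $(b,w)$-test, with $v_i=\mathbf{Var}[f_i]$ and $V=\sum_iv_i\le n$. If $V\le V_0$, fix all the $Y^u$ and apply Theorem 6 to the shifted test.

Assume $V>V_0$. Then $|\mathbf EF|\le\prod_i\sqrt{1-v_i}\le e^{-V/2}$. There is a scale $u$ for which $\Delta=2^u$ satisfies $\Delta^{10}\le V<\Delta^{11}$. Fix the strings of the other scales and absorb them into $F$. Writing $Y=Y^u$, it suffices to show that
$$|\mathbf EF(X^{\rm low}\odot Y)|=O(\Lambda2^{-4\Lambda}).\tag{6}$$

Let $q$ be the least even integer that is at least $8\Lambda/u$. Then
$$4\le q\le\Lambda,\qquad2^{8\Lambda}\le\Delta^q\le\Delta^{q+1}\le2^{9\Lambda},\qquad\Delta\ge(b\Lambda)^{10}.$$
Put $p=\Delta^{-8}$ and $\delta=2^{-200\Lambda}$. Let $T$ be the set of alive variables, and let $d_i=|B_i\cap T|$. Call a block *crowded* if $d_i\ge2$. Call an alive variable *isolated* if its block is not crowded.

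For $v\in B_i$, let $\partial_v(x)$ be half the change in $f_i$ when $x_v$ is flipped, and put $\mathrm{Inf}_v=\mathbf E|\partial_v|^2\le1$. The Fourier expansion gives
$$v_i\le\sum_{v\in B_i}\mathrm{Inf}_v\le bv_i.$$
Finally, let $\xi_i$ be independent Bernoulli variables with means $v_i$, and define
$$\pi(h)=\Pr_\xi\Big[\sum_{i\text{ crowded}}\xi_id_i\ge q\Big].$$

**Claim 7.1.** *Except with probability $O(\Lambda2^{-4\Lambda})$ over $h$, both of the following hold:*

- *(a) $\pi(h)\le2^{-8\Lambda}$ and $\sum_{i\text{ crowded}}v_i\le2q$.*
- *(b) For each color $a\in[M]$, the isolated variables of color $a$ have total influence at least $4\Lambda$.*

*Proof.* The event defining $\pi(h)$ yields a set $R\subseteq T$ of size $q$ or $q+1$ that meets only blocks with $\xi_i=1$, and meets each of them in at least two elements. A set of size $j\le q+1$ lies in $T$ with probability at most $M^j(p^j+\delta)\le2(Mp)^j$. By Lemma 3.2,
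$$\mathbf E\pi\le\sum_{j\in\{q,q+1\}}2e(bMp\sqrt V)^j\le4e\Delta^{-2q}.$$
Markov's inequality gives the first part of (a). The second follows because otherwise Chebyshev would give $\pi(h)\ge1/2$.

For (b), let $Z_a=\sum_{h(v)=a}\mathrm{Inf}_v$. Under a uniform $h$, its mean $\mu$ is at least $pV\ge\Delta^2$. Passing to a $\delta$-biased $h$ changes $\mathbf E(Z_a-\mu)^q$ by at most $\delta(2bV)^q$. The moment bound gives
$$\Pr[Z_a<\mu/2]\le8(8q/\mu)^{q/2}+\delta(2bV)^q=O(2^{-4\Lambda}).$$
By (a), crowded blocks contribute at most $2bq$ to $Z_a$. Since $\Delta^2/2-2bq\ge4\Lambda$, a union bound over the colors proves (b). ∎

Fix such an $h$. Given $x$ and the list, we can write
$$F(x\odot Y)=c(x)\cdot J(x\odot Y)\cdot\prod_{a=1}^Mg_a(\alpha_a).$$
Here $c$ is the product of the factors with no alive variable, and $J$ is the product of the crowded factors. The function $g_a$ is the product of the factors with an isolated variable of color $a$. All these functions have modulus at most 1.

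**Claim 7.2.** *Except with probability $O(\Lambda2^{-4\Lambda})$ over $x=X^{\rm low}$ and the list, $|\mathbf E_{\alpha_a}g_a|\le1/2$ for every $a$.*

*Proof.* Choose a set $I_a$ of isolated variables of color $a$ with total influence in $[4\Lambda,4\Lambda+1]$. The function
$$P_a(x)=\prod_{v\in I_a}(1-|\partial_v(x)|^2)$$
is a $(b,w^2)$-test, as each factor is computed by running two copies of a program in parallel. It has total variance at most $4\Lambda+1$ and mean at most $e^{-4\Lambda}$. Since $X^{\rm low}$ fools it, $P_a(X^{\rm low})\le1/64$ except with probability $O(2^{-4\Lambda})$.

Fix such an $x$. As a function of the string $y^{\alpha_a}$, the product $g_a$ is a product test with block-length 1 that does not depend on the list. For $v\in B_i$ we have $|\mathbf E_{x_v}f_i|^2+|\partial_v|^2\le1$. So the uniform mean of this test has modulus at most $\sqrt{P_a(x)}\le1/8$. Apply Lemma 3.1 and take a union bound over $a$. ∎

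We use the orthogonal decomposition $g=\sum_{A\subseteq[M]}g_A$ of a function on $[L]^M$ [OD14, Ch. 8]. The component $g_A$ depends only on the coordinates in $A$ and has mean zero in each of them. Write $g^{<q}$ and $g^{\ge q}$ for the sums over $|A|<q$ and $|A|\ge q$. Inclusion–exclusion gives
$$\|g_A\|_2^2=\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}\,\mathbf E\big[g(\alpha)\overline{g(\alpha')}\big],\tag{7}$$
where $\alpha,\alpha'$ are uniform, agree on $A'$, and are independent elsewhere.

**Claim 7.3.** *Let $J_x(\alpha)=J(x\odot Y)$. For every list,*
$$\mathbf E_{x=X^{\rm low}}\|J_x^{\ge q}\|_2^2\le2\cdot2^{-8\Lambda}.$$

*Proof.* First take $x$ uniform. The function $\alpha\mapsto\prod_{v\in S}Y_v$ depends on at most $|S\cap T|$ coordinates. By Parseval in $x$,
$$\mathbf E_x\|J_x^{\ge q}\|_2^2\le\sum_{|S\cap T|\ge q}|\hat J(S)|^2\le\pi(h).$$
The last inequality holds because each $f_i$ has Fourier weight $v_i$ on nonempty sets and at most $1-v_i$ on the empty set.

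By (7), $\|J_x^{\ge q}\|_2^2$ is a linear combination of functions $J(x\odot y)\overline{J(x\odot y')}$. The absolute values of the coefficients sum to at most $3^M$. Each such function is a $(b,w^2)$-test.

Its $i$-th factor is within $L_2$-distance $2\sqrt{v_i}$ of the constant $|\mathbf Ef_i|^2$. So its total variance is at most $8q\le V_0$. Replacing $x$ by $X^{\rm low}$ therefore changes the expectation by at most $3^M2^{-40\Lambda}\le2^{-8\Lambda}$. ∎

When the conclusion of Claim 7.2 holds, the product $g=\prod_ag_a$ satisfies
$$\|g^{<q}\|_2^2\le\sum_{|A|<q}4^{-(M-|A|)}\le2^{-M+2q}\le2^{-8\Lambda}.$$
Orthogonality and Cauchy–Schwarz now give
$$|\mathbf E_\alpha[J_x\,g]|\le\|g^{<q}\|_2+\|J_x^{\ge q}\|_2\le2^{-4\Lambda}+\|J_x^{\ge q}\|_2.$$
Average over $x$ and the list, and add the failure probabilities in Claims 7.1 and 7.2. By Claim 7.3, this proves (6). The total error is at most $2^{-\Lambda}\le\varepsilon$. ∎

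## 8 Pseudorandom generators for sums and read-once polynomials

In this section we prove Theorem 3 by applying Theorem 1 with a smaller error $\varepsilon'$. The first two reductions are those of [GKM18].

**Thresholds.** A threshold of $\sum_ig_i(x_{B_i})$ is a linear threshold function of the at most $D=n2^b$ indicators $\mathbf 1[x_{B_i}=a]$. Every such function has a representation with integer weights of magnitude $2^{O(D\log D)}$ [Mur71]. We may therefore assume that the sum is an integer in $(-P/2,P/2)$, for an integer $P$ with $\log P=O(D\log D)$.

The indicator of an interval in $\mathbb Z_P$ has Fourier $L_1$-norm $O(\log P)$. Each character of the sum is a product test. So $\varepsilon'=\varepsilon/O(D\log D)$ suffices.

**Abelian groups.** Again, each character of the sum is a product test. By Parseval and Cauchy–Schwarz, the statistical distance is at most $\sqrt{|G|}\,\varepsilon'$.

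**Read-once polynomials.** Let $b=\lceil\log(8n/\varepsilon)\rceil$ and take $\varepsilon'\le2^{-b}$. The AND of $b$ bits is a product test. Hence a monomial with more than $b$ variables is nonzero with probability at most $2^{1-b}$, under both the generator and the uniform distribution.

Deleting all such monomials costs total error at most $\varepsilon/2$. The remaining polynomial is a sum with block-length $b$, to which the previous two reductions apply with error $\varepsilon/2$. ∎
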